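\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{question}{Question}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\DD}{\mathbb D}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D_0}
\newcommand{\Ha}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\begin{document}
\title{On the obstruction to bounding a holomorphic chain in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract:}
Let $\Gamma$ be a real cycle of dimension $2p-1\geq3$ in $\CP^n$, or in any compact K\"ahler manifold, which bounds a holomorphic chain near each of its points. We prove that $\Gamma$ is the boundary of a global holomorphic chain plus finitely many compact real analytic Levi-flat cycles. These cycles are of three kinds:
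\begin{enumerate}
\item level sets of circle-valued pluriharmonic functions on compact varieties;
\item loops of compact varieties of dimension $p-1$;
\item level sets of proper pluriharmonic functions without compact leaves.
\end{enumerate}
Each kind occurs, and we determine the whole group of obstructions. The proof rests on a structure theorem for analytic continuation. If the maximal continuation of a germ of variety of dimension $p\geq 2$ has $H^1_c\neq0$, then it is compact, or it fibres properly over a Riemann surface, or it has two ends and carries a proper pluriharmonic function.}

\section{Results}

The boundary problem asks which real cycles of a complex manifold bound holomorphic chains. For a compact oriented submanifold $\Gamma\subset\C^n$ of dimension $2p-1\geq3$, Harvey and Lawson found a local answer: $\Gamma$ bounds exactly when it is maximally complex \cite{HL1}. In $\CP^n$ there are global obstructions. For instance, the product of a projective manifold with a real curve that does not bound is maximally complex and does not bound.

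The classical criteria in $\CP^n$ therefore contain a global condition. Harvey and Lawson require that $\Gamma$ miss a linear subspace of codimension $p-1$ \cite{HL1}, or impose conditions on moments \cite{HL2}. Dolbeault and Henkin require that enough linear slices of $\Gamma$ bound \cite{DH}. Their theorem was sharpened by Dinh \cite{D1} and carried to K\"ahler manifolds by Sarkis \cite{Sa}. Dinh also showed that the condition on slices generically implies maximal complexity \cite{D2}. These results leave open what a cycle looks like when it fails to bound. We answer this question here.

Let $(X,\omega_X)$ be a compact K\"ahler manifold of dimension $n$, and let $p\geq2$. A \emph{cycle} is a closed current $\Gamma$ of dimension $2p-1$ whose support has Hausdorff measure $\Ha^{2p}$ zero. It \emph{bounds} in an open set $U$ if $\Gamma=dT$ on $U$, where $T$ is a holomorphic $p$-chain of $U\setminus\supp\Gamma$ with locally finite mass in $U$. It \emph{bounds locally} if it bounds near every point. This is of course necessary for $\Gamma$ to bound in $X$.

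A compact oriented maximally complex submanifold of class $C^2$ is locally the graph of a CR map over a real hypersurface of $\C^p$. It therefore bounds locally if it is real analytic. By Tr\'epreau's theorem \cite{T}, it also does so if it contains no germ of complex manifold of dimension $p-1$.

A \emph{Levi-flat cycle} is a current $G_*[\Lambda]$ obtained from the following data: a complex manifold $Y$ of dimension $p$, a holomorphic map $G:Y\to X$, and a pluriharmonic function $h$ on $Y$ whose zero set $\Lambda$ is compact and contains no critical point. We orient $\Lambda$ as the boundary of $\{h<0\}$. It is a real analytic manifold, foliated by the complex hypersurfaces on which the closed form $d^ch$ vanishes.

\begin{theorem}\label{main}
Let $\Gamma$ be a cycle of dimension $2p-1\geq3$ in a compact K\"ahler manifold $X$. If $\Gamma$ bounds locally, there are finitely many Levi-flat cycles $G_{i*}[\Lambda_i]$ such that
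\[
\Gamma-\sum_i G_{i*}[\Lambda_i]
\]
is the boundary of a holomorphic $p$-chain of finite mass in $X$. Each $\Lambda_i$ is of one of the following kinds.
\begin{enumerate}
\item A level set of a pluriharmonic map $Z\to\R/\Z$, where $Z$ is a resolution of a compact analytic subset of $X$ of dimension $p$.
\item The preimage of a closed curve under a proper holomorphic map onto an open Riemann surface.
\item A level set, without compact leaves, of a proper pluriharmonic map from a complex manifold with two ends onto an open interval.
\end{enumerate}
\end{theorem}

No assumption is made on the slices, the topology or the Levi form of $\Gamma$. The following real analytic submanifolds of projective space represent the three kinds. By Proposition \ref{obs} below, none of them bounds.

\begin{example}
A real subtorus of codimension one in an abelian variety $Z\subset\CP^n$.
\end{example}

\begin{example}
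The Segre image of $\gamma\times\CP^{p-1}$, where $\gamma\subset\CP^2$ is the graph of $e^{t+1/t}$ over the unit circle.
\end{example}

\begin{example}
Take $0<q<1$, $0<q_1<q_2<1$, and a number $\lambda$ of modulus one which is not a root of unity. Consider the Cousin group $Y=(\C^*)^2/\langle(q,\lambda)\rangle$, with coordinates $(z,w)$. The quotients $A_i=Y/\langle(\lambda,q_i)\rangle$ are abelian surfaces, since their period matrices are symmetric with positive imaginary part. The homomorphism $Y\to A_1\times A_2\subset\CP^n$ is injective, and its image is a leaf of a linear foliation. The function $\log|w|$ is proper on $Y$. Its zero set is a maximally complex $3$-torus whose complex leaves are dense.
\end{example}

Theorem \ref{main} comes from a statement about analytic continuation. Let $\G$ be the set of all irreducible germs of $p$-dimensional analytic sets in $X$, and let $F:\G\to X$ send a germ to its base point. If $V$ is analytic of pure dimension $p$ in an open subset of $X$, its normalization is the set of its branches, and so is a subset of $\G$. Taken as charts, these subsets make $\G$ a normal Hausdorff complex space, and $F$ is holomorphic with discrete fibres. We call a connected component of $\G$ a \emph{maximal continuation}. It is second countable by the Poincar\'e--Volterra theorem.

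A function $h$ on a normal space is \emph{pluriharmonic} if it is locally the real part of a holomorphic function $\zeta$. The open subsets of the fibres of these functions $\zeta$ generate a finer topology, whose connected components are the \emph{leaves} of $h$.

\begin{theorem}\label{structure}
Let $M$ be a maximal continuation of dimension $p\geq2$ in a compact K\"ahler manifold. If $H^1_c(M,\Z)\neq0$, exactly one of the following holds.
\begin{enumerate}
\item $M$ is compact.
\item There is a proper holomorphic map $\rho:M\to R$ with connected fibres onto an open Riemann surface. It induces an isomorphism $H^1_c(R,\Z)\simeq H^1_c(M,\Z)$.
\item $M$ has two ends, and there is a proper pluriharmonic map $h$ from $M$ onto an open interval, with no compact leaf. The group $H^1_c(M,\Z)$ is infinite cyclic, generated by the class of a level set of $h$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{group}
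The group of cycles that bound locally, modulo those that bound in $X$, is isomorphic to
\[
\bigoplus_{M\text{ of kind }1}H^1(M,\Z)\ \oplus\bigoplus_{M\text{ of kind }2}H_1(R,\Z)\ \oplus\bigoplus_{M\text{ of kind }3}\Z .
\]
\end{corollary}

\begin{corollary}\label{chow}
Let $Y\subset\CP^n$ be a connected, locally closed complex submanifold of dimension $p\geq2$. Assume one of the following.
\begin{enumerate}
\item Some compact connected orientable real hypersurface of $Y$ does not disconnect $Y$.
\item Some smoothly bounded domain $D\Subset Y$ has three boundary components none of which bounds in $\CP^n$.
\end{enumerate}
Then $Y$ lies in a projective variety of dimension $p$, or in the union of a holomorphic one-parameter family of projective varieties of dimension $p-1$.
\end{corollary}

\begin{remark}
Theorem \ref{structure} is modelled on the theory of ends of K\"ahler manifolds due to Gromov \cite{G}, Li \cite{Li}, and Napier and Ramachandran \cite{NR1,NR2}. That theory concerns complete metrics, under hypotheses such as bounded geometry or the existence of a plurisubharmonic (psh) exhaustion. A maximal continuation is in general singular and incomplete, and no such hypothesis is available.

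We borrow from that theory the plan of attaching a pluriharmonic function to a pair of ends and deducing a fibration from a second such function. The idea that an irregular end supplies the second function is in \cite{NR2}, where it is traced to Nakai. The integral inequality of Lemma \ref{bochner} goes back to Grauert and Riemenschneider \cite{GR}.
\end{remark}

The main difficulty is to show that the level sets of the pluriharmonic function are compact. When there is no fibration, we bound volumes in a metric that also records the tangent planes of $M$ and the differential of $h$. This gives an $L\log L$ estimate for $|dh|^2$. The estimate produces gaps in the values of $h$ near each point of $X$, and King's structure theorem then applies.

\section{Proof of Theorem \ref{structure}}

Let $M$ be a noncompact maximal continuation and $N$ a connected finite unramified covering of $M$. We write $F$ also for the induced map $N\to X$. We say that $N$ is \emph{fibred} if it has a proper holomorphic map with connected fibres onto an open Riemann surface.

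The form $\omega=F^*\omega_X$ is a K\"ahler metric on the set $N^0$ of smooth points at which $F$ is an immersion. A function on $N$ is called \emph{smooth} if it is locally the pull-back of a smooth function on $X$. Since $F$ is locally finite, there are smooth partitions of unity. A \emph{ball} of $X$ is a relatively compact Euclidean ball in a chart.

A locally bounded function $h$ on $N$ which is pluriharmonic off a nowhere dense analytic set extends pluriharmonically to $N$. Indeed, it extends to a resolution and is constant on the fibres of the resolution, which are compact and connected. Along such a fibre, the local holomorphic functions with real part $h$ can be chosen real on the fibre. They then patch together, and descend by normality. The same argument shows that pluriharmonic functions descend from any normal proper modification of an open subset of $N$.

Let $\Omega\subset N$ be open. An \emph{admissible metric} on $\Omega$ is a K\"ahler metric $\beta\geq\omega$, defined on the complement $\Omega^0\subset N^0$ of a nowhere dense analytic subset of $\Omega$, which extends as a smooth form to some resolution of $\Omega$. When no metric is named we use $\omega$. Functions are integrated against $\beta^p$, and $\|\cdot\|$ is the $L^2$ norm. With $dd^c=i\partial\bar\partial$, put
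\[
(\Delta u)\,\beta^p=p\,dd^cu\wedge\beta^{p-1},\qquad
\langle du,dv\rangle\,\beta^p=p\,du\wedge d^cv\wedge\beta^{p-1}.
\]
We call $\|du\|^2$ the \emph{energy} of $u$; it increases with $\beta$. Let $H^1_0=H^1_0(\Omega,\beta)$ be the closure of the test functions on $\Omega^0$ for the norm $\|u\|+\|du\|$. Let $\D=\D(\Omega,\beta)$ be the space of almost everywhere limits of uniformly bounded sequences in $H^1_0$ with bounded energy. We use the following standard facts.
\begin{enumerate}
\item[(a)] Nowhere dense analytic sets have zero capacity, as logarithmic cut-offs on a resolution show. So neither space depends on the choice of $\Omega^0$, and both contain the bounded functions of finite energy with compact support in $\Omega$.
\item[(b)] By Mazur's lemma, the sequence defining an element of $\D$ can be taken to consist of test functions whose differentials converge in $L^2$. Hence $\int\langle du,dv\rangle=0$ if $u\in\D$ and $v$ is harmonic of finite energy. By truncation, $\D\cap L^2\subset H^1_0$.
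\item[(c)] Both spaces are stable under multiplication by bounded functions with bounded gradient. If $f_0$ is bounded of finite energy, $\kappa$ is Lipschitz, and $f-f_0$ lies in one of the spaces, then so does $\kappa(f)-\kappa(f_0)$.
\item[(d)] (Stokes.) Let $\phi$ be an $L^2$ form of degree $2p-1$ on $\Omega^0$ with $d\phi\in L^1$. If some element of $H^1_0$ equals $1$ on $\supp\phi$, then $\int d\phi=0$. To see this, multiply $\phi$ by uniformly bounded test functions approximating a truncation of that element. In particular this holds if $\phi$ has compact support in $\Omega$.
\end{enumerate}

A \emph{cut} is a smooth function $\tau:N\to[0,1]$ which takes only the values $0$ and $1$ outside a connected compact set $K$, and such that neither $\tau$ nor $1-\tau$ has compact support. Cuts exist exactly when $N$ has at least two ends.

Given a cut and a point $e\in X$, choose an open set $U$ with $K\subset U\Subset N$ and $e\notin F(\partial U)$. Choose a ball $B$ centred at $e$ which misses $F(\partial U)$. The set
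\begin{equation}\label{We}
W_e=\bigl(\{\tau=1\}\cap F^{-1}(B)\bigr)\setminus U
\end{equation}
is open and closed in $F^{-1}(B)$. If $x_j\to\infty$ in $N$, $\tau(x_j)=1$ and $F(x_j)\to e$, then $x_j\in W_e$ for large $j$.

\begin{lemma}\label{max}
Let $B$ be a ball of $X$.
\begin{enumerate}
\item After removal of a nowhere dense analytic subset, $F^{-1}(B)$ is a Stein manifold.
\item Let $W\subset F^{-1}(B)$ be open, and suppose that $\varphi\circ F\in H^1_0(W)$ for every test function $\varphi$ on $B$. Then every sequence in $W$ whose image converges in $B$ has a subsequence converging in $N$.
\item No cut belongs to $H^1_0(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Choose linear coordinates $(z,w)\in\C^p\times\C^{n-p}$ such that $z\circ F$ has generic rank $p$ on every component of $F^{-1}(B)$. The points of $M$ over $B$ at which $z\circ F$ is locally biholomorphic are the germs of graphs $w=g(z)$. Each component of the space of all germs of holomorphic maps $g$ is a domain of existence over $\C^p$. It is Stein by the theorems of Cartan--Thullen and Oka. The condition $(z,g(z))\in B$ defines a Stein open subset, and finite coverings of Stein manifolds are Stein.

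2. The current $F_*[W]$ is positive and locally rectifiable in $B$, and it is closed by (d). King's theorem \cite{K} says that such a current is a holomorphic chain. Its support $V$ contains $F(W)$, so every point of $W$ lies over a branch of $V$. The normalization of $V$ is proper over $B$, and $M$ is closed in $\G$. This gives a subsequence converging in $M$, and then one converging in $N$.

3. Take $x_j\to\infty$ with $\tau(x_j)=1$ and $F(x_j)\to e$. If $\tau\in H^1_0$, part 2 applies to $W_e$ and gives a contradiction.
\end{proof}

\begin{lemma}\label{bochner}
Let $\Omega$ be $N$, or a set $\{a<h<b\}$ with $h$ pluriharmonic on $N$, and let $\beta$ be admissible on $\Omega$. Let $f=f_0+u$, where $u\in H^1_0$, $f_0$ is smooth, and $df_0$ has compact support in $\Omega$. If $\Delta f\in L^2$, then
\[
\|dd^cf\|\leq\|\Delta f\|.
\]
Here $|dd^cf|^2$ is the sum of the squares of the eigenvalues of $dd^cf$.
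\end{lemma}

\begin{proof}
Put $Q(f)=\int(dd^cf)^2\wedge\beta^{p-2}$, so that $p(p-1)Q(f)=\|\Delta f\|^2-\|dd^cf\|^2$.

First let $S$ be a Stein manifold with any K\"ahler metric, and let $u\in H^1_0(S)$ have $\Delta u\in L^2$. By continuity of $(1-\Delta)^{-1}$ we may suppose that $g=u-\Delta u$ is a test function. Exhaust $S$ by smooth strictly pseudoconvex domains $S_j=\{r_j<0\}$. Solve $u_j-\Delta u_j=g$ on $S_j$ with zero boundary values, and write $u_j=a_jr_j$. Then
\[
Q(u_j)=\int_{\partial S_j}a_j^2\,d^cr_j\wedge dd^cr_j\wedge\beta^{p-2}\geq0 .
\]
As $u_j\to u$ in $H^1_0(S)$ and $\Delta u_j=u_j-g$ on $S_j$, we obtain $\|dd^cu\|\leq\|\Delta u\|$.

Now return to $\Omega$. Choose finitely many smooth functions $\chi_i$ on $X$, supported in balls $B_i$, with $\sum\chi_i^2=1$, and pull them back. Since $\beta\geq\omega$, smooth forms pulled back from $X$ are bounded. By Lemma \ref{max}, $\Omega^0\cap F^{-1}(B_i)$ becomes Stein after analytic subsets are removed. By (a), the first case applies to $\chi_iu$. Hence $dd^cu\in L^2$ and $Q(\chi_iu)\geq0$.

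Put $A_i=dd^c(\chi_iu)-\chi_i\,dd^cu$, which involves only $u$ and $du$. We have $\sum\chi_iA_i=u\eta$ with $\eta=\sum\chi_i\,dd^c\chi_i$. Expanding and integrating by parts gives
\[
\sum Q(\chi_iu)-Q(u)=\int\Bigl(\sum A_i^2-2\,d(u\eta)\wedge d^cu\Bigr)\wedge\beta^{p-2}.
\]
The integration by parts is justified by approximating the factor $u$ in $u\eta$ by test functions. The right side is a continuous quadratic form on $H^1_0$. It vanishes on test functions, because $Q$ does. So it is zero, and $Q(u)\geq0$. Finally,
\[
Q(f)-Q(u)=\int dd^c(f+u)\wedge dd^cf_0\wedge\beta^{p-2}=0
\]
by (d).
\end{proof}

The next two lemmas hold for any connected normal space $N$ with a holomorphic map $F$ with discrete fibres to a K\"ahler manifold. The first is the usual mean value inequality.

\begin{lemma}\label{mean}
Let $W\subset F^{-1}(B)$ be open. Let $v\geq0$ be integrable and continuous on $W\cap N^0$, with $\int_Wv\,\Delta(\varphi\circ F)\geq0$ for all test functions $\varphi\geq0$ on $B$. For $B_1\Subset B$ there are $c,r_0>0$ such that
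\[
\int_{W\cap F^{-1}(B(F(x),r))}v\ \geq\ c\,r^{2p}v(x)
\]
whenever $r\leq r_0$, $x\in W\cap N^0$ and $F(x)\in B_1$.
\end{lemma}

\begin{proof}
Take a potential of $\omega_X$ on $B$ and subtract the pluriharmonic part of its Taylor polynomial of order two at $F(x)$. The result $\psi$ is comparable to the squared distance to $F(x)$ near that point. On $W$ it satisfies $\Delta\psi=p$ and $|d\psi|^2\leq(1+C\sqrt\psi)\psi$ there, with uniform constants.

Let $\gamma$ be a smooth decreasing function, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $I(t)=\int v\,\gamma(\psi/t)$, integrating over a fixed small ball about $F(x)$. The test function $\varphi=\int_\psi^\infty\gamma(s/t)\,ds$ gives $pI\leq(1+C\sqrt t)\,tI'$. So $e^{2pC\sqrt t}\,t^{-p}I(t)$ is increasing. Its limit at $0$ is at least a fixed positive multiple of $v(x)$.
\end{proof}

\begin{lemma}\label{compact}
Let $H_j$ be bounded functions of finite energy on $N$ such that $\|dd^cH_j\|\to0$ and
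\begin{equation}\label{level}
\int_{\{s<H_j<t\}}|dH_j|^2\leq t-s\qquad\text{for all }s<t .
\end{equation}
There are constants $c_j$ such that a subsequence of $H_j-c_j$ converges to a pluriharmonic function on $N$, almost everywhere and in $L^1$ on compact subsets of $N$.
\end{lemma}

\begin{proof}
Normalize $H_j$ to have median zero on a fixed small ball in $N^0$. Fix $\alpha$ with $\frac{p-1}{2p}<\alpha<\frac12$ and put $w_j=(1+|H_j|)^\alpha-1$. By \eqref{level}, the functions $\operatorname{sgn}(H_j)w_j$ have bounded energy. As $N^0$ is connected, they are bounded in $H^1_{\rm loc}(N^0)$. We may therefore suppose that $H_j\to H$ almost everywhere.

Let $x\in N$. Choose coordinates at $F(x)$ such that, for each coordinate projection $\pi$ onto $\C^p$, the map $\pi F$ makes a neighbourhood of $x$ a finite branched covering of a ball. The sum of $w_j$ over the fibres of $\pi F$ has bounded energy on this ball, and is bounded in $L^2$ on some open subset. By the Sobolev inequality it is bounded in $L^{2p/(p-1)}$. Near $x$, the form $\omega^p$ is dominated by a multiple of the sum of the volume forms pulled back by the maps $\pi F$. So $H_j$ is bounded in $L^q$ near $x$, where $q=2\alpha p/(p-1)>1$. Thus $H_j\to H$ in $L^1_{\rm loc}(N)$, and $H$ is pluriharmonic on $N^0$.

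For smooth $\varphi\geq0$ with compact support in $N$, Kato's inequality and (a) give $\int|H_j|\,\Delta\varphi\geq-\int\varphi\,|\Delta H_j|$. Hence $\int|H|\,\Delta\varphi\geq0$. Apply Lemma \ref{mean} to a neighbourhood of $x$ which is proper over a ball. It shows that $H$ is locally bounded on $N$, so $H$ is pluriharmonic on $N$.
\end{proof}

\begin{proposition}\label{exist}
For every cut $\tau$ there is a nonconstant pluriharmonic function $h$ on $N$ with the following properties.
\begin{enumerate}
\item $h\geq\min_Kh$ where $\tau>0$, and $h\leq\max_Kh$ where $\tau<1$.
\item Let $a<\min_Kh$ and $b>\max_Kh$ belong to the open interval $h(N)$. Then $\Omega=\{a<h<b\}$ is connected, and $\frac{h-a}{b-a}-\tau\in\D(\Omega,\omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\one$ be the indicator function of $\{\tau>\frac12\}$. For $\lambda>0$, let $f$ minimize $\|df\|^2+\lambda\|f-\one\|^2$ on $\tau+H^1_0$, and let $m=m(\lambda)>0$ be the minimum. By truncation $0\leq f\leq1$, and
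\begin{equation}\label{EL}
\int\langle df,d\phi\rangle=-\lambda\int(f-\one)\phi\qquad(\phi\in H^1_0).
\end{equation}

We claim that $\lambda/m\to0$ as $\lambda\to0$. Otherwise, along a sequence, $f-\tau$ is bounded in $H^1_0$ and $\|df\|\to0$. Then $c-\tau\in H^1_0$ for a constant $c$. If $c=1$, the cut $1-\tau$ is in $H^1_0$. If $c\neq1$, multiplication by $\tau$ shows that $\tau\in H^1_0$. Both conclusions contradict Lemma \ref{max}.

Lemma \ref{bochner} now gives $\|dd^c(f/m)\|^2\leq\lambda/m\to0$. Let $\kappa$ be an increasing Lipschitz map of $[0,1]$ onto itself. Taking $\phi=\kappa(f)-f$ in \eqref{EL}, we find
\[
\int\kappa'(f)|df|^2=m-\lambda\int(f-\one)(\kappa(f)-\one)\leq m .
\]
So $f/m$ satisfies \eqref{level}. By Lemma \ref{compact}, along a sequence $\lambda\to0$, the functions $H=f/m-c_\lambda$ converge to a pluriharmonic function $h$. Taking $\phi=\tau-f$ gives $\int\langle df,d\tau\rangle=m+O(\lambda)$. Therefore $\int h\,\Delta\tau=-1$, and $h$ is not constant. In particular $h$ is an open map. Every given value of $h$ lies in $(-c_\lambda,\,1/m-c_\lambda)$ for small $\lambda$.

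Put $a_0=\min_Kh$ and $\psi(t)=\min(\arctan(t-a_0),0)$. Let $\Psi$ be the primitive of $\psi$ that vanishes on $[a_0,\infty)$. For small $\lambda$ we may take $\phi=\tau\psi(H)$ in \eqref{EL}. As $(f-\one)\phi\geq0$ outside $K$,
\[
\int\tau\,\psi'(H)|dH|^2\leq\int_K\Psi(H)\,\Delta\tau+O(\lambda/m)\longrightarrow0 .
\]
So $\psi(h)$ is locally constant on $\{\tau>0\}$. Since $h$ is open, $h\geq a_0$ there. The other half of assertion 1 is symmetric.

Let $\kappa$ be $0$ below $a$, $1$ above $b$, and affine between. For small $\lambda$, the functions $\kappa(H)-\tau$ lie in $H^1_0$, and they have bounded energy by \eqref{level}. Hence $g=\kappa(h)-\tau\in\D(N)$. By assertion 1, $g$ vanishes outside $\Omega$. If test functions $g_j$ approximate $g$ as in (b), then $\min(g_j^\pm,(g^\pm-1/j)^+)$ have compact support in $\Omega$, have bounded energy, and tend to $g^\pm$. So $g\in\D(\Omega)$. On a component of $\Omega$ that misses $K$, the function $g$ would be harmonic, hence constant by (b). Since $h$ is open, there is no such component.
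\end{proof}

Fix $\tau$ and $h$. We call the sets $\Omega$ of Proposition \ref{exist} \emph{slabs}. When working with one slab, we rescale $h$ so that $\Omega=\{0<h<1\}$.

\begin{lemma}\label{indep}
Let $\beta$ be any admissible metric on a slab $\Omega$. Then $h-\tau\in\D(\Omega,\beta)$, and
\begin{equation}\label{flux}
\int_\Omega dh\wedge d^ch\wedge\beta^{p-1}=\int_\Omega d\tau\wedge d^ch\wedge\beta^{p-1}<\infty .
\end{equation}
Moreover, if $\Delta$ is the Dirichlet Laplacian of $(\Omega,\beta)$, then $h_\lambda=\tau+(\lambda-\Delta)^{-1}\Delta\tau$ tends to $h$ in $L^1_{\rm loc}(\Omega^0)$ as $\lambda\to0$.
\end{lemma}

\begin{proof}
The function $h_\lambda$ minimizes $\|df\|^2+\lambda\|f-\tau\|^2$ on $\tau+H^1_0$. So $0\leq h_\lambda\leq1$, $\|dh_\lambda\|\leq\|d\tau\|$ and $\|\Delta h_\lambda\|^2\leq\lambda\|d\tau\|^2$. By Lemma \ref{bochner}, every limit $h'$ of the $h_\lambda$ is pluriharmonic. Also $h'-\tau\in\D(\Omega,\beta)\subset\D(\Omega,\omega)$.

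Thus $h'-h$ is $\omega$-harmonic and lies in $\D(\Omega,\omega)$, so it is constant. If this constant were not zero, $\D(\Omega,\omega)$ would contain $1$, hence $\tau$, hence $h$. Then $h$ would be constant by (b). So $h'=h$, and \eqref{flux} follows from (b).
\end{proof}

\begin{lemma}\label{density}
For every slab $\Omega$ and every $e\in X$,
\[
\int_{\Omega\cap F^{-1}(B(e,r))}dh\wedge d^ch\wedge\omega^{p-1}=o(r^{2p-2}).
\]
\end{lemma}

\begin{proof}
Take coordinates $z$ centred at $e$ and a cut-off function $\varphi$ equal to $1$ near $e$. For a small fixed $\varepsilon>0$, the metrics
\[
\beta_r=2\omega+\varepsilon F^*dd^c\bigl(\varphi\log(|z|^2+r^2)\bigr),\qquad0\leq r\leq1,
\]
are admissible. In \eqref{flux} we may change $\tau$ by a smooth function with compact support, so as to have $e\notin F(\supp d\tau)$. Thus the total mass of $dh\wedge d^ch\wedge\beta_r^{p-1}$ is continuous at $r=0$. These nonnegative forms converge almost everywhere as $r\to0$, so they converge in $L^1$. In particular their mass over $\{|z|<r\}$ tends to $0$. On that set $\beta_r\geq c\,r^{-2}\omega$.
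\end{proof}

\begin{proposition}\label{fibre}
Suppose that $h$ has a compact leaf, or that some slab $\Omega$ carries a pluriharmonic function $k$ which is not an affine function of $h$. Then $N$ is fibred.
\end{proposition}

\begin{proof}
A \emph{box} is a chart $(t,y)\in\DD\times\DD^{p-1}$ of the smooth part of $N$ in which $h$ depends only on $t$. Its \emph{plaques} are the sets $P_t=\{t\}\times\DD^{p-1}$. At a generic point of any leaf, $N$ is smooth and $\zeta$ is a constant plus a power of a coordinate. So the union of the boxes meets every leaf. This union is open and connected.

Near a compact leaf, the local functions $\zeta$ can be shifted by constants so as to vanish on the leaf. They then patch to a proper map from a relatively compact neighbourhood of the leaf onto a disc.

\medskip\noindent\textit{First step.} We find a box with two properties. For almost every $t$, the set $F(P_t)$ lies in an irreducible compact analytic set $C_t\subset X$ of dimension $p-1$. Each point of $X$ lies on $C_t$ only for a null set of $t$.

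If there is a compact leaf, this follows from the proper map just described. Suppose instead that $k$ is given. Comparing \eqref{flux} for $\omega$ and for $\omega+dk\wedge d^ck$, we get
\[
\int dh\wedge d^ch\wedge dk\wedge d^ck\wedge\omega^{p-2}
=\int d\tau\wedge d^ch\wedge dk\wedge d^ck\wedge\omega^{p-2}=0 ,
\]
the last equality by Stokes. So $\partial k=f\,\partial h$, with $f$ holomorphic off an analytic set and $df\wedge\partial h=0$. If $f$ is constant, it is not real, and we replace it by the nonconstant holomorphic function $k-\bar fh$. In either case we obtain a holomorphic submersion $f$ with $df\wedge\partial h=0$, on the complement $\Omega^0\subset N^0$ of a nowhere dense analytic set.

Choose a box in $\Omega^0$ in which $t$ is an affine function of $f$ and $\partial h=a(t)\,dt$ does not vanish. Let $L_t$ be the component containing $P_t$ of the corresponding fibre of $f$. The union of the $L_t$ is open, and $\partial h=a(t)\,dt$ holds throughout it. By \eqref{flux} and Fubini's theorem, almost every $L_t$ has finite volume.

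Apply Lemma \ref{indep} to $\beta=\omega+dh\wedge d^ch$. It gives $h(1-h)\in\D(\Omega,\beta)$. So there are uniformly bounded test functions $g_j$ on $\Omega^0$, tending to $h(1-h)$ almost everywhere, with
\[
\int dg_j\wedge d^cg_j\wedge dh\wedge d^ch\wedge\omega^{p-2}\longrightarrow0 .
\]
For almost every $t$, a subsequence of $g_j|_{L_t}$ then converges in $H^1_0(L_t)$ to a positive constant. Thus $F_*[L_t]$ is closed, and by King's theorem it is a positive holomorphic chain in $X$. Let $C_t$ be its component containing $F(P_t)$. If $e\in C_t$, Lelong's inequality gives $C_t$ volume at least $c\,r^{2p-2}$ in $B(e,r)$. By Lemma \ref{density}, this happens only for a null set of $t$.

\medskip\noindent\textit{Second step.} We pass to all boxes. Let $\mathcal C$ be the Barlet space of compact analytic $(p-1)$-cycles of $X$ of volume at most $v$. It is a compact complex space \cite{B,Lb}. Choose $v$ so that it contains $C_t$ for uncountably many $t$. For every box, the set
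\[
\mathcal I=\{(t,C)\in\DD\times\mathcal C:\ F(P_t)\subset|C|\}
\]
is analytic. Its projection to $\DD$ is therefore discrete or equal to $\DD$. By connectedness it is $\DD$ for every box. So every plaque $P_t$ determines an irreducible compact analytic set $C_t\supset F(P_t)$ of dimension $p-1$.

Fix a plaque, say $P_0$. Choose a holomorphic disc $s\mapsto(t(s),C(s))$ in $\mathcal I$ with $t(0)=0$ and $t$ nonconstant. The map $(s,y)\mapsto(s,F(t(s),y))$ has image in a $p$-dimensional irreducible component of $\{(s,z):z\in|C(s)|\}$. It lifts to the normalization $\mathcal Y$ of that component. Let $\sigma:\mathcal Y\to\DD$ and $G:\mathcal Y\to X$ be the projections.

The map $\sigma$ is proper and has a section, so its fibres $\mathcal Y_s$ are connected. Generic smoothness on a resolution shows that all but countably many of them are irreducible. For these, $G(\mathcal Y_s)=C_{t(s)}$.

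For $e\in X$, the set $\sigma(G^{-1}(e))$ is analytic. So, for $t$ near $0$, the point $e$ lies on $C_t$ either for countably many $t$ or for all but countably many. By connectedness the same alternative holds at every plaque, and the first step excludes the second one. Thus $\sigma(G^{-1}(e))$ is discrete. Since $(\sigma,G)$ is finite, $G$ has discrete fibres.

\medskip\noindent\textit{Third step.} Send each point of $\mathcal Y$ to the image under $G$ of the germ of $\mathcal Y$ at that point. This lifts $G$ to an open holomorphic map $\mathcal Y\to M$. Let $\mathcal Y'$ be the component of $\mathcal Y\times_MN$ determined by the box. On $\mathcal Y'$ the pull-back of $h$ equals $h(t(\sigma))$, because this is so on an open subset. Hence the image in $N$ of the fibre $\mathcal Y'_0$ is open and compact in the topology of the leaves. It contains $P_0$, so the leaf through $P_0$ is compact.

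Thus every leaf is compact, and has a neighbourhood mapped properly onto a disc by $\zeta$. The Stein factorizations of these maps make the space of leaves a Riemann surface, over which $N$ is proper. This surface carries the nonconstant harmonic function $h$, so it is open.
\end{proof}

Until the end of the proof of Proposition \ref{proper}, \emph{we assume that $N$ is not fibred}. For a slab $\Omega$ and $c<1$, put
\[
\Sigma_c=\{x\in\Omega:\ \tau(x)>0,\ h(x)\leq c\}.
\]

\begin{lemma}\label{volume}
Let $\Phi$ be a meromorphic map from $\Omega$ to a compact K\"ahler manifold $X'$, and let $\beta=\omega+\Phi^*\omega_{X'}$. Then $\Sigma_c$ has finite volume for $\beta$. Consequently some element of $H^1_0(\Omega,\beta)$ equals $1$ on $K\cup\Sigma_c$.
\end{lemma}

\begin{proof}
Suppose the volume is infinite. Choose compact sets $A_j\subset\Sigma_c\cap\Omega^0\cap\{\tau=1\}$ whose volumes tend to infinity. Let $\mu_j$ be the indicator function of $A_j$ divided by its volume, and put $u_j=(\lambda_j-\Delta)^{-1}\mu_j$. By Lemma \ref{indep}, we can choose $\lambda_j>0$ so small that
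\[
\int u_j\,\Delta\tau=\int\mu_j\,(h_{\lambda_j}-\tau)\leq\frac{c-1}2<0 .
\]
Each $u_j$ is bounded. Lemma \ref{bochner} gives $\|dd^cu_j\|\leq\|\Delta u_j\|\leq\|\mu_j\|\to0$. If $\kappa$ is increasing and Lipschitz, with $\kappa(0)=0$ and $|\kappa|\leq1$, then
\[
\int\kappa'(u_j)|du_j|^2\leq\int\mu_j\,\kappa(u_j)\leq1 .
\]
So \eqref{level} holds.

The normalized graph of $\Phi$ maps to $X\times X'$ with discrete fibres, and the induced metric is $\beta$. Apply Lemma \ref{compact} to this space. A subsequence of $u_j-c_j$ converges to a pluriharmonic function $k$, which descends to $\Omega$. It is not constant, since $\int k\,\Delta\tau<0$.

By (b) and (c), $\int\langle d\arctan(u_j-c_j),dh\rangle=0$. The functions $\arctan(u_j-c_j)$ have bounded energy by \eqref{level}. Passing to the weak limit gives
\[
\int\frac{\langle dk,dh\rangle}{1+k^2}=0 .
\]
So $k$ is not an affine function of $h$. This contradicts Proposition \ref{fibre}.

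For the last assertion, take a smooth $\chi:[0,1]\to[0,1]$ equal to $1$ on $[0,c]$ and to $0$ near $1$. Then $\tau\chi(h)\in\D\cap L^2$. Take its maximum with a compactly supported cut-off function equal to $1$ on $K$.
\end{proof}

We now choose $\Phi$. Fix $e\in X$. Let $\mathcal T$ be the tautological bundle on the Grassmann bundle of $p$-planes in $TX$, and let $P$ be the projective completion of $\mathcal T^*$. Let $X'$ be the product of $P$ with the blow-up of $X$ at $e$. It is a compact K\"ahler manifold. The first component of $\Phi$ sends $x$ to the plane $dF(T_xN)$ together with the linear form $\partial h(x)$. The second component is the lift of $F$. Denote the resulting metric by $\beta_e$.

\begin{lemma}\label{entropy}
For $c<1$,
\[
\int_{\Sigma_c}\log\bigl(2+|\partial h|_\omega\bigr)\,dh\wedge d^ch\wedge\beta_e^{p-1}<\infty .
\]
\end{lemma}

\begin{proof}
For $0<\varepsilon<1$, the function
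\[
L_\varepsilon(\xi)=\log(1+|\xi|^2)-\log(1+\varepsilon|\xi|^2)
\]
on $\mathcal T^*$ is nonnegative and extends smoothly to $P$. The form $dd^c\log(1+|\xi|^2)$ also extends smoothly. Moreover $dd^c\log|\xi|^2\geq-C\omega_P$, and this bound survives composition with a convex increasing function of slope at most $1$. Hence $dd^cL_\varepsilon\leq C\omega_P$, with $C$ independent of $\varepsilon$.

Pull $L_\varepsilon$ back by $\Phi$. Let $\chi$ be smooth and convex, with $\chi''\geq1$ on $[0,c]$ and $\chi=0$ near $1$. Put $\psi=\tau\chi(h)\geq0$. Lemma \ref{volume} allows us to apply (d) to $(L_\varepsilon d^c\psi-\psi\,d^cL_\varepsilon)\wedge\beta_e^{p-1}$. We obtain
\[
\int L_\varepsilon\,dd^c\psi\wedge\beta_e^{p-1}=\int\psi\,dd^cL_\varepsilon\wedge\beta_e^{p-1}\leq C\int\psi\,\beta_e^p<\infty .
\]
The difference $dd^c\psi-\tau\chi''(h)\,dh\wedge d^ch$ is smooth with compact support on a resolution. There $\log(1+|\partial h|_\omega^2)$ has at most logarithmic singularities, so this difference contributes a bounded amount. Let $\varepsilon\to0$ and use monotone convergence. The integral over $K$ is finite for the same reason, and \eqref{flux} completes the proof.
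\end{proof}

\begin{proposition}\label{proper}
If $N$ is not fibred, the map $h:N\to h(N)$ is proper.
\end{proposition}

\begin{proof}
Suppose that $x_j\to\infty$ while $h(x_j)$ stays in a compact subset of $h(N)$. Pass to a subsequence, and replace $(\tau,h)$ by $(1-\tau,-h)$ if necessary. For a large slab $\Omega$ we then have
\[
x_j\in\Omega,\qquad\tau(x_j)=1,\qquad h(x_j)\leq c_0<1,\qquad F(x_j)\to e .
\]
Take $B$ and $W_e$ as in \eqref{We}, with coordinates $z$ centred at $e$, and put $W=W_e\cap\Omega$. We shall find a value in $(c_0,1)$ which $h$ omits on the part of $W$ over a neighbourhood of $e$. Fix $c_0<c_1<c_2<1$.

\medskip\noindent\textit{First step: choice of a projection.}
Let $\chi$ be smooth on $[0,1]$ and zero near $1$. Lemma \ref{volume} for the metric $\omega$, together with (d), gives
\begin{equation}\label{ddc}
dd^cF_*\bigl(\chi(h)[W]\bigr)=F_*\bigl(\chi''(h)\,dh\wedge d^ch\wedge[W]\bigr)\qquad\text{in }B .
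\end{equation}
Take $\chi$ convex and positive on $[0,c_2]$, and apply Lemma \ref{mean} to $v=\chi(h)$. Let $A$ be the closure in $B$ of $F(W\cap\{h\leq c_2\})$. The finite measure $F_*(v\,\omega^p|_W)$ gives mass at least $c\,r^{2p}$ to small balls of radius $r$ centred on $A$, locally uniformly. So $A$ has locally finite measure $\Ha^{2p}$.

Let $\pi:\C^n\to\C^p$ be a unitary map followed by the standard projection. Let $J_\pi(x)\leq1$ be the modulus of the complex Jacobian of $\pi$ on $dF(T_xN)$. For almost every $\pi$, the function $J_\pi$ is positive almost everywhere on $W$, and $\Ha^1(A\cap\ker\pi)=0$ by \cite{Sh}. We claim that for almost every $\pi$ we also have
\begin{equation}\label{lines}
\int_{W\cap\{h\leq c_2\}}\log\Bigl(2+\frac{|\partial h|_\omega}{J_\pi}\Bigr)\,dh\wedge d^ch\wedge\bigl(dd^c\log|\pi F|^2\bigr)^{p-1}<\infty .
\end{equation}
Indeed,
\[
dd^c\log|\pi z|^2\leq\frac{|z|^2}{|\pi z|^2}\,dd^c\log|z|^2,\qquad F^*dd^c\log|z|^2\leq C\beta_e .
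\]
As functions of $\pi$, the factor $(|z|/|\pi z|)^{2p-2}$ is in $L^q$ for $q<p/(p-1)$, and $\log J_\pi$ is in $L^q$ for every finite $q$. By unitary invariance their norms do not depend on the point. H\"older's inequality and Lemma \ref{entropy} show that the average of \eqref{lines} over $\pi$ is finite.

Fix such a $\pi$. There are balls $B'\subset\C^p$ and $B''\subset\ker\pi$, centred at $0$, with $B'\times B''\Subset B$ and $A\cap(\overline{B'}\times\partial B'')=\emptyset$. Put $W'=W\cap F^{-1}(B'\times B'')$.

\medskip\noindent\textit{Second step: traces.}
For smooth $\chi$ vanishing on $[c_2,1]$, define an integrable function on $B'$ by
\[
u_\chi(z')=\sum_{x\in W',\ \pi F(x)=z'}\chi(h(x)).
\]
By \eqref{ddc}, $dd^cu_\chi$ is the direct image of $\chi''(h)\,dh\wedge d^ch$, which is a form with integrable coefficients. If $\chi$ is convex, $u_\chi$ thus agrees almost everywhere with a nonnegative psh function, and we use that representative. It is locally bounded. Taking $\chi>0$ on $[0,c_1]$ and shrinking $B'$, we find an integer $\nu$ such that almost every fibre of $\pi F|_{W'}$ has at most $\nu$ points with $h\leq c_1$.

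Let $\chi$ be convex and zero on $[c_1,1]$. We claim that $u_\chi$ is continuous on $\ell\cap B'$ for almost every complex line $\ell$ through $0$. The restriction to $\ell$ is subharmonic and locally bounded, so its Riesz measure has no atom at $0$. By Fubini's theorem, for almost every $\ell$ this measure has, up to a constant factor, the density
\[
\delta(z')=\sum_{x\in W',\ \pi F(x)=z'}\chi''(h(x))\,|g(x)|^2 .
\]
Here $g(x)$ is the complex derivative of $h\circ(\pi F)^{-1}$ along $\ell$, so $|g|\leq C|\partial h|_\omega/J_\pi$. There are at most $\nu$ terms with $h\leq c_1$. Summing over these, we have
\[
\delta\log(2+\delta)\leq C\sum|g|^2\log(2+|g|).
\]
The form $(dd^c\log|z'|^2)^{p-1}$ is a multiple of the average of the currents $[\ell]$. So \eqref{lines} shows that $\delta\log(2+\delta)$ is integrable on almost every $\ell$. The logarithmic potential of such a density is continuous, because $\delta\log\frac1r\leq\delta\log(2+\delta)+\frac1r$. This proves the claim.

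\medskip\noindent\textit{Third step: a gap in the values of $h$.}
Choose smooth functions $\eta_0,\dots,\eta_\nu$ with values in $[0,1]$ and disjoint supports in $(c_0,c_1)$, such that $\eta_i=1$ on an open interval $I_i$. Choose a convex $\chi_0$, zero on $[c_1,1]$, such that every $\chi_0+\eta_i$ is convex. Put $v_i=u_{\chi_0+\eta_i}-u_{\chi_0}$.

We have $\sum v_i\leq\nu$ almost everywhere. Averaging over small balls gives $\sum v_i(0)\leq\nu$, so $v_i(0)<1$ for some $i$. By the second step, on almost every line $\ell$ we have $v_i<1$ in a disc about $0$. Almost every fibre over that disc then contains no point with $h\in I_i$.

Let $\chi$ be convex and zero on $[c_1,1]$, with $\chi''$ supported in $I_i$ and positive at some $c_*\in I_i$. The formula for $\delta$ shows that $u=u_\chi$ is harmonic near $0$ on almost every line. So the psh function
\[
\tilde u(z')=\frac1{2\pi}\int_0^{2\pi}u(e^{i\theta}z')\,d\theta
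\]
equals $u(0)$ on a compact circled set $E\subset B'$ of positive measure.

The polynomial hull of such a set contains a neighbourhood of $0$. To recall why, note that the homogeneous parts of a polynomial $Q$ are bounded on $E$ by $\max_E|Q|$. As $E$ is not pluripolar, the Bernstein--Walsh inequality \cite{Kl} gives $|Q|\leq2\max_E|Q|$ on a fixed ball about $0$. Apply this to the powers of $Q$.

Hence $\tilde u\leq u(0)$ near $0$. The means of $u$ over small spheres thus equal $u(0)$, so $dd^cu=0$ near $0$. Since $\pi F$ has generic rank $p$ and $h$ is open, there is a ball $B_1$ about $e$ such that $h$ omits the value $c_*$ on $W\cap F^{-1}(B_1)$.

The set $W_1=W\cap F^{-1}(B_1)\cap\{h<c_*\}$ is therefore open and closed in $\Omega\cap F^{-1}(B_1)$. It lies in $\Sigma_{c_*}$, so by Lemma \ref{volume} it satisfies the hypothesis of part 2 of Lemma \ref{max}. But it contains $x_j$ for large $j$, and $x_j\to\infty$. This is a contradiction.
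\end{proof}

\begin{proof}[End of the proof of Theorem \ref{structure}]
Suppose that $N$ is not fibred and has a cut $\tau$. By Propositions \ref{exist} and \ref{proper}, at infinity $h$ tends to its supremum where $\tau=1$ and to its infimum where $\tau=0$. By Proposition \ref{fibre}, $h$ has no compact leaf, and the function attached to any other cut is an affine function of $h$. So every cut agrees with $\tau$ or $1-\tau$ near infinity. We conclude that \emph{if $N$ is not fibred, it has at most two ends}.

Now suppose that $M$ is neither compact nor fibred. We claim that $H^1_c(M,\Z)\to H^1(M,\Z)$ is zero. Otherwise there is a surjection $\pi_1(M)\to\Z$ which vanishes on all loops outside a compact set. Reduction modulo $3$ gives a connected triple covering $N$, trivial near infinity. It has at least three ends, so it is fibred. The deck transformations permute the fibres, because these are the maximal connected compact analytic subsets. Hence $M$ is fibred, a contradiction.

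So $H^1_c(M,\Z)$ is the group of locally constant integer-valued functions on the space of ends, modulo constants. If it is not zero, $M$ has exactly two ends, and we are in case 3. The three cases are exclusive, since in case 2 every pluriharmonic function is constant on the fibres.

It remains to compute $H^1_c$ when $\rho:M\to R$ is a fibration. By the Leray spectral sequence, it suffices to show that $\mathrm R^1\rho_*\Z$ has no nonzero section with compact support. This follows if, for every disc $D\subset R$, a class $\xi\in H^1(\rho^{-1}(D),\Z)$ which vanishes near one fibre is zero.

Pull $\xi$ back to a resolution; this is injective on $H^1$. Off a discrete subset of $D$ the resolution is a fibre bundle with connected fibres, so there $\xi$ comes from a class on the base. Take a small holomorphic disc centred on a special fibre and not contained in it. The image of its boundary winds a nonzero number of times about the puncture, and $\xi$ vanishes on that boundary. So the class on the base is zero. Since removal of a divisor is injective on $H^1$, we get $\xi=0$.
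\end{proof}

\section{Proof of Theorem \ref{main}}

We first identify the obstruction to bounding with a cohomology class on $\G$. Let $U\subset\G$ be open, and let $h$ be a pluriharmonic function on $U$, nowhere locally constant, with compact zero set. Let $\mathcal B$ be the sheaf on $\G$ of locally bounded integer-valued functions that are locally constant off a closed null set, taken modulo equality almost everywhere.

The indicator function of $\{h<0\}$ defines a section of $\mathcal B/\Z$ on $U$. It is supported on $\{h=0\}$, so it extends by zero to $\G$. Its coboundary is the \emph{class of the level set}
\[
\xi(U,h)\in H^1_c(\G,\Z)=\bigoplus_MH^1_c(M,\Z).
\]
After shrinking $U$, nearby levels are compact and have the same class. By Sard's theorem we may therefore suppose that $0$ is a regular value of $h$ on a resolution of $U$. The level set then defines a Levi-flat cycle $\Lambda(U,h)$ in $X$.

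\begin{proposition}\label{obs}
There is a homomorphism $o$ from the group of locally bounding cycles to $H^1_c(\G,\Z)$ whose kernel consists of the cycles that bound in $X$. Each $\Lambda(U,h)$ bounds locally, and $o(\Lambda(U,h))=\xi(U,h)$.
\end{proposition}

\begin{proof}
Let $\mathcal Z$ be the sheaf of holomorphic $p$-chains on $X$. Let $\mathcal R$ be the sheaf of currents of integration, of locally finite mass, on holomorphic $p$-chains defined off a closed set of measure $\Ha^{2p}$ zero.

The Harvey--Shiffman theorem \cite{HS} says that a closed locally rectifiable current of bidimension $(p,p)$, with support of measure $\Ha^{2p+1}$ zero, is a holomorphic chain. So the sequence
\[
0\longrightarrow\mathcal Z\longrightarrow\mathcal R\stackrel d\longrightarrow d\mathcal R\longrightarrow0
\]
is exact, and a section $T$ of $\mathcal R$ is a holomorphic chain off $\supp dT$. The locally bounding cycles are thus the global sections of $d\mathcal R$. Such a cycle bounds exactly when its coboundary $o(\Gamma)\in H^1(X,\mathcal Z)$ vanishes.

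The stalk of $\mathcal Z$ at $e$ is the free abelian group on the fibre $F^{-1}(e)\subset\G$. Hence the map $g\mapsto F_*(g[\G])$ identifies $F_!\Z$, the direct image with proper supports, with $\mathcal Z$. The functor $F_!$ is exact because $F$ has discrete fibres. As $X$ is compact, it follows that $H^1(X,\mathcal Z)=H^1_c(\G,\Z)$.

The same formula maps $F_!\mathcal B$ to $\mathcal R$. It gives a morphism from the exact sequence
\[
0\longrightarrow F_!\Z\longrightarrow F_!\mathcal B\longrightarrow F_!(\mathcal B/\Z)\longrightarrow0
\]
to the previous one. This morphism sends the section defined by $\{h<0\}$ to $\Lambda(U,h)$. The last assertion follows from the naturality of the coboundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{group}]
By Proposition \ref{obs}, it suffices to write every element of every $H^1_c(M,\Z)$ as a sum of classes $\xi(U,h)$ of the stated kinds. Note that $\xi(U,-h)=-\xi(U,h)$. We go through the cases of Theorem \ref{structure}.

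If $M$ is compact, it is the normalization of the analytic set $F(M)$, and it has a K\"ahler resolution $Z$. By Hodge theory, a nonzero class $\xi\in H^1(M,\Z)$ is represented on $Z$ by the real part of a closed holomorphic $1$-form. Integration gives a pluriharmonic map $h:Z\to\R/\Z$. Over small open subsets of $M$ the class vanishes, so $h$ has real-valued lifts there and descends to $M$. The integer parts of these lifts define a section of $\mathcal B/\Z$ with coboundary $\pm\xi$. So $\pm\xi$ is the class of a level set of $h$.

In case 2, the group $H^1_c(R,\Z)\simeq H_1(R,\Z)$ is generated by real analytic simple closed curves. Each of them is the circle $|t|=1$ for a holomorphic coordinate $t$ on an annulus. Take $h=\log|t\circ\rho|$.

In case 3 the assertion is part of Theorem \ref{structure}. The leaves on a resolution are the preimages of the leaves on $M$, so none of them is compact.

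This proves Theorem \ref{main}. It also shows that $o$ is surjective, which gives Corollary \ref{group}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chow}]
The manifold $Y$ is an open subset of a maximal continuation $M$. If $M$ is compact or fibred, the conclusion follows from Chow's theorem. Otherwise we have seen that $M$ has at most two ends and that $H^1_c(M,\Z)\to H^1(M,\Z)$ is zero. Then no loop has nonzero intersection number with a compact oriented real hypersurface of $Y$. This excludes the first hypothesis.

For the same reason, each boundary component of $D$ separates $M$. The sides that do not contain $D$ are pairwise disjoint, so at most two of them fail to be relatively compact. The direct image of a relatively compact side is a holomorphic chain bounded, up to sign, by the corresponding component. This excludes the second hypothesis.
\end{proof}

\section{Remark and open questions}

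Theorem \ref{main} fails without the K\"ahler hypothesis. On the Hopf surface $(\C^2\setminus\{0\})/2^{\Z}$, consider the form $\eta=d^c\log|z|^2$. Its differential is the pull-back of a positive form on $\CP^1$. For a Levi-flat cycle $G_*[\Lambda]$, Stokes' formula gives $\int_\Lambda d^ch\wedge G^*d\eta=0$. So each leaf maps to a point of $\CP^1$, and $G^*d\eta$ vanishes on $\Lambda$. The closed form $\eta\wedge d\eta$ therefore has integral zero on all Levi-flat cycles and on all boundaries. Its integral on the unit sphere, which bounds locally, is not zero.

\begin{question}
A smooth maximally complex manifold which contains complex hypersurfaces need not bound locally. Does every compact one in $\CP^n$ still differ by the boundary of a holomorphic chain from a cycle, possibly of low regularity, laminated by complex manifolds of dimension $p-1$?
\end{question}

\begin{question}
In a compact complex manifold that is not K\"ahler, is the obstruction group generated by the images of compact Levi-flat hypersurfaces and of compact pseudoconvex ones?
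\end{question}

\end{document}
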